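\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}

\newtheorem{thmI}{Theorem}
\newtheorem{corI}[thmI]{Corollary}
\newtheorem{questI}[thmI]{Question}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\A}{\mathbb{A}}
\newcommand{\Pg}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Ad}{Ad}

\title{Polynomial automorphisms all of whose orbits are Zariski dense}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By a theorem of Lane, every automorphism of the affine plane preserves a proper non-empty algebraic subset. We prove that, in characteristic zero, the plane is the only affine space of positive dimension with this property. For every $n\geqslant 3$ we give explicit tame automorphisms of $\A^n$ all of whose orbits are Zariski dense, with any positive integer as dynamical degree. The proof confronts a valuative lower bound on the degrees of the forward iterates with an upper bound coming from the backward iterates. As an application, we obtain such an automorphism on the product of $\A^3$ with any homogeneous space of a connected linear algebraic group.
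\end{abstract}

\section*{Introduction}

Let $f$ be an automorphism of an irreducible variety $X$ over an algebraically closed field $k$ of characteristic zero. A Zariski closed subset $Z\subset X$ is \emph{invariant} if $f(Z)=Z$. We say that $f$ is \emph{minimal} if its only invariant subsets are $\emptyset$ and $X$, or equivalently if every orbit is Zariski dense. Such automorphisms are called wild in \cite{RRZ}, a word which has another meaning for affine spaces.

The existence of one dense orbit is a mild condition: when $k$ is uncountable, it holds as soon as $f$ preserves no non-constant rational function (\cite{AC}). Minimality is far more restrictive. It is conjectured that a projective variety with a minimal automorphism is an abelian variety, and that the automorphism has zero entropy (\cite{RRZ}, \cite{OZ}). For an affine variety of positive dimension, minimality is a classical notion of ring theory, since it is equivalent to the simplicity of the skew Laurent ring $k[X][\theta^{\pm1};f^*]$ (\cite[Theorem 1.8.5]{MR}).

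The first case to consider is that of the affine space. A non-trivial translation of $\A^1$ is minimal. On the other hand Lane, answering a question of Abhyankar, proved that no automorphism of $\A^2$ is minimal (\cite{Lane}). This contrasts with the case of vector fields, since polynomial rings in any number of variables carry derivations without non-trivial invariant ideals (\cite{Sha}, \cite{Jor}). To our knowledge, it has not been decided whether Lane's theorem extends to any dimension $n\geqslant3$. We show that it extends to none.

\medskip

We write $n=m+1$ and denote by $(x,y_0,\ldots,y_{m-1})$ the coordinates on $\A^n$. Recall that the dynamical degree of a polynomial automorphism is $\lambda_1(f)=\lim_r \deg(f^r)^{1/r}$.

\begin{thmI}\label{main}
For all integers $m\geqslant2$ and $d\geqslant1$, the automorphism
\[
f:(x,y_0,\ldots,y_{m-1})\longmapsto (x+1,\ y_1,\ \ldots,\ y_{m-1},\ y_0+x\,y_{m-1}^d+1)
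\]
of $\A^{m+1}$ is minimal. Moreover $\deg(f^r)=1+d+\cdots+d^r$ for all $r\geqslant0$, so that $\lambda_1(f)=d$.
\end{thmI}

These maps are tame and defined over $\Z$. For $d\geqslant 2$ they show that, on an affine variety, minimality is compatible with exponential degree growth. Together with Lane's theorem, they answer the question in every dimension.

\begin{corI}\label{cor_dim}
Let $n\geqslant1$. The space $\A^n$ has a minimal automorphism if and only if $n\neq2$. Equivalently, $k[x_1,\ldots,x_n]$ has a $k$-automorphism $\sigma$ for which $k[x_1,\ldots,x_n][\theta^{\pm1};\sigma]$ is a simple ring if and only if $n\neq 2$.
\end{corI}

Bell's extension of the Skolem--Mahler--Lech theorem (\cite{Bell}) gives a second consequence.

\begin{corI}\label{cor_generic}
Every orbit of an automorphism of Theorem \ref{main} meets every hypersurface in a finite set.
\end{corI}

For instance, take a sequence satisfying $u_{i+2}=u_i+iu_{i+1}^d+1$ and a non-zero polynomial $h$ in three variables. Whatever the initial values, $h(i,u_i,u_{i+1})$ vanishes for only finitely many $i$.

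\medskip

Theorem \ref{main} comes from a criterion which applies to a whole family of maps. For $P\in k[x,y]$, set
\[
f_P(x,y_0,\ldots,y_{m-1})=(x+1,\ y_1,\ \ldots,\ y_{m-1},\ y_0+P(x,y_{m-1})).
\]
These are non-autonomous versions of the shift-like maps of Bedford and Pambuccian (\cite{BP}). A \emph{periodic section} is the graph of a morphism $\A^1\to\A^m$ which is invariant under a positive iterate of $f_P$. Such a curve is an obvious obstruction to minimality, and it turns out to be the only one.

\begin{thmI}\label{criterion}
Let $m\geqslant2$ and $P\in k[x,y]$. Then $f_P$ is minimal if and only if it has no periodic section. If $\deg_y P\geqslant2$, then every proper invariant subset is a finite disjoint union of periodic sections.
\end{thmI}

Here is the idea of the proof when $d=\deg_yP\geqslant2$. Consider an invariant subset whose generic fiber over the $x$-axis has dimension $j\geqslant1$. We find in this fiber a curve, and a place of this curve, at which $y_{m-1}$ has a larger pole than the other coordinates. This inequality propagates under iteration and prevents all cancellations, so the degree of the $r$-th image of the curve is at least $d^r$. But the backward iterates only have degree about $d^{r/(m-1)}$, and B\'ezout's inequality bounds the same degree by a constant times $d^{r(j-1)/(m-1)}$. This forces $j=m$. When $j=0$, the translation leaves no room for a branch point, and the subset is a union of sections.

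The propagation of a dominant coordinate is classical for H\'enon maps (\cite{FM}), and is used in valuative form on the affine quadric threefold in \cite[\S5]{Dang}. Our upper bound adapts to subvarieties the estimate $\deg(g^{-1})\leqslant\deg(g)^{n-1}$ of \cite{BCW}. The absence of invariant curves for an autonomous H\'enon map is due to Bedford and Smillie (\cite{BS}). When $d=1$, we combine a linear version of the same comparison with a geometric form of the Picard--Vessiot construction (\cite{vdPS}).

\medskip

Finally, we use our examples as the base of further skew products. A homogeneous space, such as $\A^2$ or a projective space, need not have a minimal automorphism. It acquires one after adding three variables.

\begin{thmI}\label{homogeneous}
Let $Y$ be a homogeneous space of a connected linear algebraic group. Then $\A^3\times Y$ has a minimal automorphism.
\end{thmI}

All our examples lie over a translation of the line. In positive characteristic a translation has finite order, and our method says nothing about affine spaces. This leaves the following problem.

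\begin{questI}
Does every minimal automorphism $f$ of $\A^n$, $n\geqslant 1$, admit a polynomial $h$ such that $h\circ f=h+1$? Does $\A^n$ have a minimal automorphism over some algebraically closed field of positive characteristic?
\end{questI}

\subsection*{Structure of the paper}

General properties of skew products are collected in \S\ref{sec_general}, and the degree estimates in \S\ref{sec_estimates}. We combine them in \S\ref{sec_proof} to prove Theorems \ref{main} and \ref{criterion} and the two corollaries. Theorem \ref{homogeneous} is proved in \S\ref{sec_homogeneous}.

\section{General facts on skew products}\label{sec_general}

This section fixes the notation and describes the invariant curves of $f_P$. We then attach an algebraic group to any group extension of a minimal automorphism.

\subsection{The recurrence associated to $f_P$}

Fix $m\geqslant2$ and $P\in k[x,y]$. Put $K=k(x)$ and $\sigma=f_P^*$. Then $\sigma$ extends to a ring automorphism of $K[y_0,\ldots,y_{m-1}]$, which acts on $K$ by $x\mapsto x+1$. For $i\in\Z$ we set $y_i=\sigma^i(y_0)$. This agrees with the previous notation for $0\leqslant i<m$, and
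\begin{equation}\label{rec}
y_{i+m}=y_i+P(x+i,\,y_{i+m-1})\qquad\text{for all } i\in\Z.
\end{equation}

\subsection{Periodic sections}

\begin{lem}\label{lem_curves}
Let $Z$ be an invariant subset of $f_P$. The following properties hold.
\begin{enumerate}
\item[(i)] Every irreducible component of $Z$ dominates the $x$-axis.
\item[(ii)] If $\dim Z=1$, then $Z$ is a finite disjoint union of periodic sections.
\end{enumerate}
\end{lem}

\begin{proof}
The components of $Z$ are permuted by $f_P$, so each of them is invariant under an iterate $f_P^N$ with $N\geqslant1$. As $x\circ f_P^N=x+N$, the function $x$ is constant on none of them. This proves (i).

Suppose that $\dim Z=1$, and give $Z$ its reduced structure. Let $\Omega\subset\A^1$ be the largest open set over which $x:Z\to\A^1$ is finite and \'etale. It is non-empty by (i), since the characteristic is zero. Its complement is a finite set stable under $x\mapsto x+1$, hence is empty. Since $\A^1$ is simply connected, $Z$ is a finite disjoint union of sections, and these are permuted by $f_P$.
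\end{proof}

Periodic sections are easily excluded. We use the convention $\deg0=-\infty$.

\begin{lem}\label{lem_nosection}
Suppose that $\deg P(x,q(x))>\deg q$ for every $q\in k[x]$. Then $f_P$ has no periodic section.
\end{lem}

\begin{proof}
Let $s:\A^1\to\A^{m+1}$ be a section of $x$ such that $f_P^N(s(x))=s(x+N)$ for some $N\geqslant 1$, and put $q_i=y_i\circ s\in k[x]$. Then $q_{i+N}(x)=q_i(x+N)$, so the sequence $(\deg q_i)$ is periodic. Choose $i$ such that $\deg q_{i+m-1}$ is maximal. By \eqref{rec},
\[
q_{i+m}(x)-q_i(x)=P(x+i,\,q_{i+m-1}(x)).
\]
The left hand side has degree at most $\deg q_{i+m-1}$. The right hand side has larger degree, by the assumption applied to $q(x)=q_{i+m-1}(x-i)$. This is a contradiction.
\end{proof}

\begin{ex}\label{ex_P}
The assumption of the lemma holds for $P=xy^d+1$ with $d\geqslant1$. Indeed $P(x,0)=1$, and $P(x,q)$ has degree $1+d\deg q$ if $q\neq0$. It also holds for $P=y^d+x$ with $d\geqslant2$, since $P(x,q)$ then has degree $1$ if $q$ is constant and degree $d\deg q$ otherwise.
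\end{ex}

\subsection{Extensions by an algebraic group}

The next lemma is the construction of the Galois group of a linear difference equation (see \cite[Chapter 1]{vdPS}), in the form that we need. Because the base is minimal, the reduction of the structure group is defined everywhere.

\begin{lem}\label{lem_reduction}
Let $f$ be a minimal automorphism of a smooth irreducible variety $B$, let $G$ be a linear algebraic group and let $\gamma:B\to G$ be a morphism. Define $F(b,g)=(f(b),\gamma(b)g)$ on $B\times G$. There exist a closed subgroup $H\subset G$ and a morphism $s:B\to G/H$ such that:
\begin{enumerate}
\item[(i)] $s(f(b))=\gamma(b)s(b)$ for all $b\in B$;
\item[(ii)] the $F$-invariant set $T=\{(b,g)\mid gH=s(b)\}$ contains no invariant subset other than $\emptyset$ and $T$.
\end{enumerate}
\end{lem}

\begin{proof}
By noetherianity, we can choose $T$ minimal among the non-empty invariant subsets of $B\times G$. Right translations commute with $F$, so each set $Th$ with $h\in G$ is also minimal, and is either equal to $T$ or disjoint from it. Let $H$ be the closed subgroup $\{h\mid Th=T\}$. Then every non-empty fiber of $T\to B$ is a single coset $gH$.

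The components of $T$ which do not dominate $B$ are permuted by $F$. The closure of their image is a proper invariant subset of $B$, so there are no such components. Similarly, the complement of the image of $T$ is stable under $f$ and is not dense, so it is empty.

The image $T/H$ of $T$ in $B\times G/H$ is closed. It maps bijectively onto $B$ and all its components dominate $B$, so it is irreducible. In characteristic zero, a bijective morphism from an irreducible variety to a normal one is an isomorphism, by Zariski's main theorem. Hence $T/H$ is the graph of a morphism $s$, and (i) expresses the invariance of $T$.
\end{proof}

\section{Valuative estimates}\label{sec_estimates}

We now estimate the growth of the solutions of \eqref{rec} in both directions. We treat the non-linear case in \S\ref{sub_nonlinear} and the linear case in \S\ref{sub_linear}. The inequality of \S\ref{sub_henon} is only needed for Theorem \ref{homogeneous}.

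\subsection{Forward and backward growth}\label{sub_nonlinear}

In this subsection we assume that $d=\deg_yP\geqslant2$. Let $L$ be a field containing $K$, together with a morphism of $K$-algebras $K[y_0,\ldots,y_{m-1}]\to L$. We keep the notation $y_i$ for the images in $L$. For a real valuation $\nu$ on $L$ which is trivial on $K$, we set
\[
a_i(\nu)=\max(0,-\nu(y_i)).
\]

\begin{lem}\label{lem_forward}
The sequence $a_i=a_i(\nu)$ has the following properties.
\begin{enumerate}
\item[(i)] If $a_{m-1}>\max(a_0,\ldots,a_{m-2})$, then $a_{m-1+r}=d^ra_{m-1}$ for all $r\geqslant0$.
\item[(ii)] If $(a_i)_{i\in\Z}$ is bounded, then it is identically zero.
\end{enumerate}
\end{lem}

\begin{proof}
The polynomial $P(x+i,y)\in K[y]$ has degree $d$, and $\nu$ is trivial on $K$. Hence
\begin{equation}\label{pole}
-\nu\big(P(x+i,y_{i+m-1})\big)=d\,a_{i+m-1}\qquad\text{whenever } a_{i+m-1}>0.
\end{equation}
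Suppose that $a_{i+m-1}>\max(a_i,\ldots,a_{i+m-2})$. Then \eqref{rec} and \eqref{pole} give $a_{i+m}=d\,a_{i+m-1}$, so the same inequality holds with $i+1$ in place of $i$. Assertion (i) follows by induction.

The same two equations give $d\,a_{i+m-1}\leqslant\max(a_i,a_{i+m})$ for all $i\in\Z$. Thus $d\sup_i a_i\leqslant\sup_i a_i$, which proves (ii).
\end{proof}

For $r\geqslant0$, we denote by $F_r$ the $K$-automorphism of $\A^m_K$ with components $(y_r,\ldots,y_{r+m-1})$.

\begin{lem}\label{lem_backward}
One has $\deg(F_r^{-1})\leqslant d^{\lceil r/(m-1)\rceil}$.
\end{lem}

\begin{proof}
For $l\geqslant 1-m$, let $b_l$ be the degree of $y_{r-l}$ as a polynomial in $y_r,\ldots,y_{r+m-1}$ over $K$. Then $b_l=1$ for $1-m\leqslant l\leqslant0$. Solving \eqref{rec} for $y_i$, we get
\[
b_l\leqslant\max(b_{l-m},\ d\,b_{l-m+1})\qquad\text{for } l\geqslant1.
\]
By induction $b_l\leqslant d^{\lceil l/(m-1)\rceil}$ for all $l\geqslant0$. The components of $F_r^{-1}$ correspond to $r-m+1\leqslant l\leqslant r$.
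\end{proof}

\subsection{Linear recurrences}\label{sub_linear}

When $P$ is linear in $y$, the relevant valuation is the one given by the degree in $x$.

\begin{prop}\label{prop_linear}
Let $a\in k[x]$ be non-constant. Let $Q$ be a free $k[x]$-module of finite rank $j\geqslant1$, with an additive bijection $\sigma$ such that $\sigma(p(x)\eta)=p(x+1)\sigma(\eta)$. Suppose that $Q$ is generated by $\eta_0,\ldots,\eta_{m-1}$, where the elements $\eta_i=\sigma^i(\eta_0)$ satisfy
\begin{equation}\label{reclin}
\eta_{i+m}=\eta_i+a(x+i)\,\eta_{i+m-1}\qquad\text{for all } i\in\Z.
\end{equation}
Then $j=m$.
\end{prop}

\begin{proof}
Clearly $j\leqslant m$. Put $e=\deg a\geqslant1$ and fix a basis of $Q$. The degree of a vector or of a matrix is the largest degree of its entries. Since $Q\neq0$, no $\eta_i$ is zero, so $\delta_i=\deg\eta_i$ is a non-negative integer. Below, $C$ denotes various constants independent of $r$.

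\smallskip
\textbf{Step 1}: We show that $\delta_r\geqslant er-C$ for $r\geqslant0$.

Put $\mu_i=\max(\delta_i,\ldots,\delta_{i+m-2})$. Suppose that $\delta_{i+m-1}<\mu_i$ for all $i\geqslant0$. Then $(\mu_i)_{i\geqslant 0}$ is non-increasing and $\mu_{i+m-1}<\mu_i$ for all $i\geqslant 0$, which is impossible for non-negative integers. So $\delta_{i+m-1}\geqslant\mu_i$ for some $i\geqslant 0$. By \eqref{reclin} we then have $\delta_{i+m}=\delta_{i+m-1}+e\geqslant\mu_{i+1}$. By induction the degree increases by $e$ at every later step, as claimed.

\smallskip
\textbf{Step 2}: We show that $\delta_r\leqslant \frac{j-1}{m-1}\,er+C$ for $r\geqslant0$.

By \eqref{reclin}, $\delta_i\leqslant\max(\delta_{i+m},\,e+\delta_{i+m-1})$. Hence $\delta_{-r}\leqslant er/(m-1)+C$. For $r\in\Z$, let $M_r(x)$ be the matrix whose columns are the images of the basis vectors under $\sigma^r$. These matrices have entries in $k[x]$ and satisfy
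\[
M_r(x)\,M_{-r}(x+r)=\mathrm{Id},
\]
so their determinants lie in $k^*$. The basis vectors are fixed $k[x]$-linear combinations of $\eta_0,\ldots,\eta_{m-1}$, whence $\deg M_{-r}\leqslant er/(m-1)+C$. Cramer's rule gives $\deg M_r\leqslant(j-1)\deg M_{-r}$, and the claim follows from $\delta_r\leqslant\deg M_r+\delta_0$.

\smallskip
Letting $r$ tend to infinity in the two steps, we obtain $j\geqslant m$.
\end{proof}

\subsection{An inequality in dimension three}\label{sub_henon}

Here $m=2$ and $P=y^d+x$ with $d\geqslant2$. We write $\deg_y$ for the total degree in $(y_0,y_1)$. The following inequality is analogous to the height inequality for H\'enon maps of \cite{Sil}.

\begin{lem}\label{lem_convex}
Every non-zero $h\in K[y_0,y_1]$ satisfies
\[
\deg_y(\sigma h)+\deg_y(\sigma^{-1}h)\geqslant d\,\deg_y(h).
\]
\end{lem}

\begin{proof}
By \eqref{rec}, the leading form of $y_i$ is $y_1^{d^{i-1}}$ for $i\geqslant1$, and $\pm y_0^{d^{-i}}$ for $i\leqslant0$. Consider the finite products $w=\prod_{i\in\Z}y_i^{e_i}$ with $0\leqslant e_i<d$. The leading form of $w$ is $\pm y_0^\alpha y_1^\beta$, where
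\[
\alpha=\sum_{i\leqslant0}e_id^{-i},\qquad \beta=\sum_{i\geqslant1}e_id^{i-1}.
\]
Each pair $(\alpha,\beta)\in\mathbb{N}^2$ occurs exactly once. These products therefore form a $K$-basis of $K[y_0,y_1]$, and the degree of a polynomial is the largest degree of a basis element occurring in it.

The map $\sigma$ permutes this basis, and one has $\deg_y(\sigma w)\geqslant d\beta$ and $\deg_y(\sigma^{-1}w)\geqslant d\alpha$. We conclude by choosing $w$ occurring in $h$ with $\alpha+\beta=\deg_y(h)$.
\end{proof}

\section{Proof of Theorem \ref{main} and Theorem \ref{criterion}}\label{sec_proof}

If $f_P$ has a periodic section, then the union of its images is an invariant curve, and $f_P$ is not minimal. We prove the remaining assertions of Theorem \ref{criterion} according to the degree of $P$ in $y$, and then deduce the other statements.

\subsection{The non-linear case}

By Lemma \ref{lem_curves}, the case $\deg_yP\geqslant2$ of Theorem \ref{criterion} reduces to the following result.

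\begin{thm}\label{thm_nonlinear}
Suppose that $d=\deg_yP\geqslant2$. Then the only invariant subset of $f_P$ of dimension at least two is $\A^{m+1}$.
\end{thm}

\begin{proof}
Let $Z$ be an invariant subset of dimension $j+1$ with $j\geqslant1$. Keeping only its components of maximal dimension, we may assume that $Z$ is equidimensional. By Lemma \ref{lem_curves}.(i), its generic fiber $Z_K\subset\A^m_K$ has pure dimension $j$. The ideal $I\subset K[y_0,\ldots,y_{m-1}]$ of $Z_K$ satisfies $\sigma(I)=I$. Let $p\in\Pg^m_K$ be the point at infinity of the $y_{m-1}$-axis.

\smallskip
\textbf{Step 1}: The closure of $Z_K$ in $\Pg^m_K$ contains $p$.

Suppose the contrary. Then some homogeneous form of degree $e\geqslant 1$ vanishes on this closure but not at $p$. So $I$ contains a polynomial
\[
y_{m-1}^e+\sum_{l=1}^e c_l(y_0,\ldots,y_{m-2})\,y_{m-1}^{e-l},\qquad \deg c_l\leqslant l,
\]
together with its images under all the powers of $\sigma$. Let $W$ be an irreducible component of $Z$, and let $L\supset K$ be its function field. For every real valuation $\nu$ on $L$ which is trivial on $K$, these relations imply
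\[
a_{i+m-1}(\nu)\leqslant\max(a_i(\nu),\ldots,a_{i+m-2}(\nu))\qquad\text{for all } i\in\Z,
\]
since otherwise $y_{i+m-1}^e$ would have a strictly larger pole than the other terms. Hence
\begin{equation}\label{bounded}
a_i(\nu)\leqslant\max(a_0(\nu),\ldots,a_{m-1}(\nu))\qquad\text{for all } i\geqslant0.
\end{equation}

Let $X$ be the normalization of the closure of $W_K$ in $\Pg^m_K$, and let $D$ be the pull-back to $X$ of the hyperplane at infinity. For $\nu=\ord_E$, where $E$ is a prime divisor of $X$, the right hand side of \eqref{bounded} is the coefficient of $E$ in $D$. Therefore the $K$-vector space $V\subset L$ spanned by the $y_i$ with $i\geqslant0$ is contained in $H^0(X,\mathcal{O}(D))$, and has finite dimension.

Choose $N\geqslant1$ such that $f_P^N(W)=W$. Then $\sigma^N$ induces an automorphism of $L$ which maps $K$ onto $K$ and $V$ into $V$. It preserves the dimension of $K$-subspaces, so $\sigma^N(V)=V$. It follows that $y_i\in V$ for all $i\in\Z$.

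Since $X$ has positive dimension and $D$ is ample, $D$ has a component $E$. The sequence $(a_i(\ord_E))_{i\in\Z}$ is bounded because all the $y_i$ lie in $H^0(X,\mathcal{O}(D))$, and it is not identically zero. This contradicts Lemma \ref{lem_forward}.(ii).

\smallskip
\textbf{Step 2}: We find a curve whose images have large degree.

We now work over an algebraic closure $\bar K$ of $K$. By Step 1, there is an irreducible curve $\Gamma\subset Z_{\bar K}$ whose closure contains $p$. Let $\nu$ be the order of vanishing at a point of the smooth projective model of $\Gamma$ lying above $p$. The functions $1/y_{m-1}$ and $y_i/y_{m-1}$, for $0\leqslant i\leqslant m-2$, vanish at $p$. Thus
\[
a_{m-1}(\nu)>\max(a_0(\nu),\ldots,a_{m-2}(\nu)).
\]
By Lemma \ref{lem_forward}.(i), the last coordinate has a pole of order at least $d^r$ at some place of the curve $F_r(\Gamma)$. The order of such a pole is at most the degree of the curve, so
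\begin{equation}\label{lower}
\deg F_r(\Gamma)\geqslant d^r\qquad\text{for all } r\geqslant0.
\end{equation}

\smallskip
\textbf{Step 3}: We bound the same degree from above.

Define the degree of a closed subset of $\A^m_{\bar K}$ as the sum of the degrees of all its irreducible components. B\'ezout's inequality states that $\deg(X_1\cap X_2)\leqslant\deg X_1\cdot\deg X_2$ for any two closed subsets (\cite[Theorem 1]{Hei}).

Since $\sigma^r(I)=I$, equations for $F_r(Z_{\bar K})$ are obtained from those of $Z_{\bar K}$ by replacing $x$ with $x+r$ in the coefficients. The two sets are thus conjugate under a field automorphism of $\bar K$, and have the same degree.

Choose successively $h_1,\ldots,h_{j-1}\in\bar K[y_0,\ldots,y_{m-1}]$ vanishing on $\Gamma$, in such a way that $h_l$ vanishes identically on no component of dimension at least two of $Z_{\bar K}\cap\{h_1=\cdots=h_{l-1}=0\}$. The last intersection $Z_{\bar K}\cap\{h_1=\cdots=h_{j-1}=0\}$ has dimension one, so $\Gamma$ is one of its components. Hence $F_r(\Gamma)$ is a component of
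\[
F_r(Z_{\bar K})\cap\{h_1\circ F_r^{-1}=\cdots=h_{j-1}\circ F_r^{-1}=0\}.
\]
B\'ezout's inequality and Lemma \ref{lem_backward} give
\begin{equation}\label{upper}
\deg F_r(\Gamma)\leqslant \deg(Z_{\bar K})\,\Big(\prod_{l=1}^{j-1}\deg h_l\Big)\; d^{(j-1)\lceil r/(m-1)\rceil}.
\end{equation}
Comparing \eqref{lower} and \eqref{upper} as $r$ tends to infinity, we get $j\geqslant m$. Thus $Z=\A^{m+1}$.
\end{proof}

\subsection{The linear case}

It remains to treat $P=a(x)y+b(x)$ with $a,b\in k[x]$. We assume that $f_P$ has no periodic section, and we prove that it is minimal.

First, $a$ is not constant. Indeed, a non-zero linear difference operator with constant coefficients is a non-zero power series in $d/dx$, so it is surjective on $k[x]$. If $a$ were constant, we could find $q\in k[x]$ with $q(x+m)-a\,q(x+m-1)-q(x)=b(x)$, and the graph of $(q(x),\ldots,q(x+m-1))$ would be invariant.

Let $G=\GL_m\ltimes k^m$ be the affine group, and write $f_P(x,y)=(x+1,\gamma(x)y)$ with $\gamma:\A^1\to G$. We apply Lemma \ref{lem_reduction} to the translation of $B=\A^1$, and obtain $H$, $s$ and $T$. Denote by $\bar g\in\GL_m$ the linear part of $g\in G$, and by $\bar H$ the image of $H$ in $\GL_m$.

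\begin{lem}\label{lem_irreducible}
The group $\bar H$ acts irreducibly on $k^m$.
\end{lem}

\begin{proof}
Let $E\subset k^m$ be an $\bar H$-stable subspace of dimension $j\geqslant1$. The subspaces $E_x=\bar gE$, where $gH=s(x)$, form a subbundle $\mathcal{E}$ of $\A^1\times k^m$. By Lemma \ref{lem_reduction}.(i), it is invariant under the map $(x,y)\mapsto(x+1,\bar\gamma(x)y)$, which is $f_{a(x)y}$.

Let $Q$ be the module of regular functions on $\mathcal{E}$ which are linear on the fibers. It is free of rank $j$ over $k[x]$, and it is generated by the restrictions $\eta_0,\ldots,\eta_{m-1}$ of the coordinates. The pull-back by $f_{a(x)y}$ acts on $Q$ and satisfies the assumptions of Proposition \ref{prop_linear}. Hence $j=m$.
\end{proof}

The translations in $H$ form a closed subgroup of $k^m$, hence a vector subspace, and this subspace is stable under $\bar H$. By Lemma \ref{lem_irreducible} it is either $0$ or $k^m$.

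Suppose that it is $0$. Then $H\simeq\bar H$ has a faithful irreducible representation, so its unipotent radical is trivial and $H$ is linearly reductive. Its affine action on $\A^m$ therefore fixes a point $v$. The graph of $x\mapsto s(x)v$ is then invariant under $f_P$, contrary to our assumption.

So $H$ acts transitively on $\A^m$. Let $Z$ be an invariant subset of $f_P$ containing a point $(c,w)$. Choose $g_1\in G$ with $(c,g_1)\in T$, and put $v=g_1^{-1}w$. The set
\[
\{(x,g)\in T\mid (x,gv)\in Z\}
\]
is closed, invariant and non-empty, so it equals $T$ by Lemma \ref{lem_reduction}.(ii). For each $x\in\A^1$, the fiber of $Z$ over $x$ thus contains $gHv=\A^m$, where $gH=s(x)$. We conclude that $Z=\A^{m+1}$, and Theorem \ref{criterion} is proved. \qed

\subsection{Proof of Theorem \ref{main} and of its corollaries}

\begin{proof}[Proof of Theorem \ref{main}]
We have $f=f_P$ for $P=xy^d+1$. By Lemma \ref{lem_nosection} and Example \ref{ex_P} it has no periodic section, so it is minimal by Theorem \ref{criterion}. For the total degree in all the variables, \eqref{rec} gives by induction $\deg y_{m+r}=1+d\deg y_{m-1+r}$ for $r\geqslant0$. Hence $\deg(f^r)=\deg y_{m-1+r}=1+d+\cdots+d^r$.
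\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_dim}]
A translation settles the case $n=1$, and Theorem \ref{main} the case $n\geqslant3$. For $n=2$, Lane's theorem \cite{Lane} asserts that every $k$-automorphism of $k[x_1,x_2]$ preserves a non-zero proper ideal. Finally, for a commutative ring $R$, the ring $R[\theta^{\pm1};\sigma]$ is simple if and only if $\sigma$ has infinite order and preserves no non-zero proper ideal (\cite[Theorem 1.8.5]{MR}). For $R=k[x_1,\ldots,x_n]$ with $n\geqslant1$, this is equivalent to minimality.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_generic}]
Let $z$ be a point and $S$ a hypersurface. By Bell's theorem \cite{Bell}, which holds for any automorphism of an affine variety in characteristic zero, the set $\{r\in\Z\mid f^r(z)\in S\}$ is the union of a finite set and of finitely many progressions $r_0+N\Z$ with $N\geqslant 1$. If such a progression occurred, the orbit of $z$ would lie in $S\cup f(S)\cup\cdots\cup f^{N-1}(S)$, and would not be dense.
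\end{proof}

\section{Application to homogeneous spaces}\label{sec_homogeneous}

Let $G$ be a connected linear algebraic group. We construct a minimal automorphism of $\A^3\times G$ of the form $F(b,g)=(f(b),\gamma(b)g)$. If $Y$ is a homogeneous space of $G$, then $F$ descends to $\A^3\times Y$. The induced automorphism is again minimal, since the preimage of an invariant subset is invariant. This will prove Theorem \ref{homogeneous}.

\subsection{Choice of the skew product}

Let $U\subset G$ be the subgroup generated by the unipotent elements. It is closed, connected and normal, and $G/U$ is a torus through which every character of $G$ factors. Choose $g_0\in G$ whose image in $G/U\simeq\mathbb{G}_m^l$ has distinct prime numbers as coordinates. Then
\begin{equation}\label{character}
\chi(g_0)\text{ is not a root of unity, for every non-trivial character }\chi\text{ of }G.
\end{equation}
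Choose unipotent elements $u_1,\ldots,u_e$ generating a dense subgroup of $U$, and polynomials $p_1,\ldots,p_e\in k[t]$ such that $p_i(i)=1$ and $p_i$ vanishes at the other points of $\{0,\ldots,e\}$. Set
\[
u(t)=\prod_{i=1}^e\exp\big(p_i(t)\log u_i\big).
\]
Then $u(0)=1$, and the elements $u(t)$ generate a dense subgroup of $U$.

Put $C=2^{\dim G}\sum_i\deg p_i$. For every representation $\rho$ of $G$ of dimension at most $2^{\dim G}$, the entries of $\rho(u(t))^{\pm1}$ are polynomials of degree at most $C$. We fix an integer $d>2C+2$ and define
\[
f(x,y_0,y_1)=(x+1,\ y_1,\ y_0+y_1^d+x),\qquad \gamma(x,y_0,y_1)=g_0\,u(y_1).
\]
The automorphism $f$ is minimal by Lemma \ref{lem_nosection}, Example \ref{ex_P} and Theorem \ref{criterion}. As before we write $\sigma=f^*$.

\begin{lem}\label{lem_cocycle}
Let $\rho:G\to\GL(V)$ be a representation of dimension at most $2^{\dim G}$. Let $z_1,\ldots,z_q:\A^3\to V$ be non-zero morphisms such that
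\[
\sigma z_i=c\,\rho(\gamma)\,z_{\pi(i)}\qquad (1\leqslant i\leqslant q),
\]
for some $c\in k^*$ and some permutation $\pi$. Then each $z_i$ depends only on $x$, and takes its values in the subspace $V^U$ of vectors fixed by $U$.
\end{lem}

\begin{proof}
Let $\delta$ be the largest degree in $(y_0,y_1)$ of a component of one of the $z_i$. Since $\sigma^{-1}y_1=y_0$, we have
\[
\sigma z_i=c\,\rho(g_0u(y_1))\,z_{\pi(i)},\qquad \sigma^{-1}z_{\pi(i)}=c^{-1}\rho(g_0u(y_0))^{-1}z_i .
\]
So all the components of the $\sigma^{\pm1}z_i$ have degree at most $\delta+C$ in $(y_0,y_1)$. Lemma \ref{lem_convex} gives $d\delta\leqslant2\delta+2C$, hence $\delta=0$ by the choice of $d$.

The relation now reads $z_i(x+1)=c\,\rho(g_0)\rho(u(t))z_{\pi(i)}(x)$ for all $x$ and $t$. Comparing with $t=0$, we see that $z_{\pi(i)}(x)$ is fixed by every $u(t)$, hence by $U$.
\end{proof}

\subsection{Proof of Theorem \ref{homogeneous}}

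Apply Lemma \ref{lem_reduction} to $f$ and $\gamma$. We obtain a closed subgroup $H$ and a morphism $s:\A^3\to G/H$. By assertion (ii) of that lemma, it suffices to show that $H=G$.

\smallskip
\textbf{Step 1}: The identity component $H^\circ$ is normal in $G$.

Let $\mathfrak{h}\subset\mathfrak{g}$ be the Lie algebras of $H$ and $G$. Put $r=\dim\mathfrak{h}$, $V=\bigwedge^r\mathfrak{g}$ and $\rho=\bigwedge^r\Ad$. The line $\ell=\bigwedge^r\mathfrak{h}$ is stable under $H$, so $b\mapsto\rho(s(b))\ell$ is a morphism from $\A^3$ to $\Pg(V)$. Line bundles on $\A^3$ are trivial, so it lifts to a nowhere vanishing morphism $z:\A^3\to V$. Invertible functions on $\A^3$ are constant, so $\sigma z=c\,\rho(\gamma)z$ for some $c\in k^*$.

By Lemma \ref{lem_cocycle}, $z$ is a polynomial in $x$ with values in $V^U$. Decompose it as $z=\sum_\chi z_\chi$ according to the weights of the torus $G/U$. Then $z_\chi(x+1)=c\,\chi(g_0)z_\chi(x)$. Looking at leading coefficients, we get $c\,\chi(g_0)=1$ whenever $z_\chi\neq0$. By \eqref{character}, only one weight occurs. The line $\rho(s(b))\ell$ is therefore stable under $G$, and so is $\ell$. Thus $\mathfrak{h}$ is stable under $\Ad(G)$, and $H^\circ$ is normal.

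\smallskip
\textbf{Step 2}: The group $G'=G/H^\circ$ is trivial.

The map $G'\to G/H$ is a finite \'etale cover and $\A^3$ is simply connected. Hence $s$ has a finite non-empty set of lifts $s_1,\ldots,s_q:\A^3\to G'$. The map $s_i\mapsto\gamma^{-1}\cdot(s_i\circ f)$ permutes them, so $s_i\circ f=\gamma\,s_{\pi(i)}$ for some permutation $\pi$.

Suppose that $G'$ is not trivial. Then it has a non-trivial representation $(\rho,V)$ of dimension at most $2^{\dim G}$. Indeed, one can take the adjoint representation if $G'$ is not commutative. Otherwise $G'$ is a product of copies of $\mathbb{G}_m$ and $\mathbb{G}_a$, and it has a non-trivial representation of dimension one or two.

We view $\rho$ as a representation of $G$. For each non-zero $v\in V$, Lemma \ref{lem_cocycle} applied to the morphisms $z_i=\rho(s_i)v$ shows that $\rho(s_1(b))v\in V^U$ for all $b$. Hence $V^U=V$, and $\rho$ is a sum of characters. In particular $G'$ has a non-trivial character $\chi$.

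The functions $\chi\circ s_i$ are invertible on $\A^3$, hence constant, and they satisfy $\chi\circ s_i=\chi(g_0)\cdot\chi\circ s_{\pi(i)}$. Taking the product over $i$, we get $\chi(g_0)^q=1$, which contradicts \eqref{character}. Therefore $H=G$, and $F$ is minimal. \qed

\end{document}
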